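\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GP}{\mathsf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\Sp}{\mathbb S}

\begin{document}

\title[Polyharmonic operators in curved spaces]{Lord Rayleigh's Conjecture for Polyharmonic Operators\\ in Curved Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Lord Rayleigh's conjecture for clamped problems of arbitrary order $2m$ in curved space forms. In the hyperbolic space of dimension $n\geq 2m+1$, geodesic balls minimize the first Dirichlet eigenvalue of $(-\Delta)^m$ among open sets of \emph{any} prescribed volume. On the sphere of dimension $n\geq 2m+1$ the same holds for the conformally covariant operator of order $2m$. For $(-\Delta)^m$ on the sphere we prove it for all volumes when $n$ is large, and for small volumes when $n\geq 4m+3$. In each case balls are the only optimal sets, up to null sets. The proofs use neither rearrangements nor an isoperimetric inequality. We show that a non-radial minimizer would be unstable under conformal deformations of the geodesic spheres around a suitable point, and we exclude annuli by a disconjugacy argument.
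\end{abstract}

\maketitle

\section{Introduction}

Lord Rayleigh asked which clamped plate of given area has the lowest fundamental tone. We study this question for operators of arbitrary even order on spheres and hyperbolic spaces. The methods developed for plates depend on the order being four, and in curved spaces they have led to restrictions on the volume. We replace them by a second variation argument that is insensitive to the sign of the eigenfunction. We first review what is known.

\subsection{Historical aspects}

Rayleigh \cite{Ray} conjectured in 1877 that the disc is optimal both for fixed membranes and for clamped plates. The membrane case is the Faber--Krahn inequality. Its proof by rearrangement extends to space forms and to manifolds of positive Ricci curvature \cite{BM}.

For plates, Szeg\H o \cite{Sz} proved the conjecture assuming that the first eigenfunction has one sign, which is not always true. Talenti \cite{Ta} rearranged the positive and negative parts separately and arrived at a problem on two balls. This led to the proofs by Nadirashvili \cite{Na} in dimension $2$ and by Ashbaugh and Benguria \cite{AB} in dimensions $2$ and $3$. The two-ball problem does not give the sharp constant for $n\geq4$, see Ashbaugh and Laugesen \cite{AL}. These dimensions were settled recently by Suragan \cite{Su} and by Dai, Sun and Zhang \cite{DSZ1,DSZ2}. They use a nonlinear function of $u$ and $|\nabla u|$, together with pointwise identities for the Hessian of $u$.

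The curved case was initiated by Krist\'aly, using the two-ball method. He treated small plates in Cartan--Hadamard manifolds of dimensions $2$ and $3$ in \cite{K1}. In \cite{K2} he considered manifolds of positive Ricci curvature, with all volumes allowed in dimensions $2$ and $3$ and a lower bound on the volume in higher dimensions. See also Krist\'aly and Mondino \cite{KM} for non-smooth spaces.

For $(-\Delta)^m$ with $m\geq3$, the Euclidean literature contains results on the existence \cite{Le} and regularity \cite{DHN} of minimizers. We know of no published result that identifies the optimal shape in a curved space for any $m\geq 3$.

\subsection{Main results}

Let $M$ be the sphere $\Sp^n$ or the hyperbolic space $\mathbb H^n$, with curvature $\kappa=1$ or $\kappa=-1$. Other curvatures follow by scaling. We write $|E|$ for the volume of $E\subset M$ and $A=-\Delta$ for the Laplace--Beltrami operator. We consider operators
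\begin{equation}\label{P}
P=\prod_{j=1}^m(A+\mu_j),\qquad m\geq2,\quad \mu_j\in\mathbb R .
\end{equation}
The \emph{fundamental tone} of an open set $\Omega\subset M$ is
\[
\Lambda_P(\Omega)=\inf_{0\neq u\in C_c^\infty(\Omega)}\frac{\int_M uPu}{\int_M u^2}.
\]
On a smooth bounded domain this is the first eigenvalue of $P$ with the clamped conditions $u=\partial_{\mathbf n}u=\dots=\partial_{\mathbf n}^{m-1}u=0$. The case $P=A^2$ is the clamped plate. Besides the powers $A^m$, the main examples are the conformally covariant (GJMS) operators
\begin{equation}\label{GJMS}
\GP_k=\prod_{j=1}^k(A+c_j),\qquad c_j=\kappa\Big(\frac n2-j\Big)\Big(\frac n2+j-1\Big),\qquad \GP_0=1 .
\end{equation}
Here $\GP_1$ is the conformal Laplacian and $\GP_2$ is the Paneitz operator. We denote by $\Omega^\star$ a geodesic ball with $|\Omega^\star|=|\Omega|$.

\begin{theorem}[\textbf{Lord Rayleigh's conjecture; hyperbolic spaces}]\label{thH}
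Let $m\geq2$ and $n\geq2m+1$. Let $P=(-\Delta)^m$, or more generally let $P$ be as in \eqref{P} with all $\mu_j\geq0$, or let $P=\GP_m$. Then every open set $\Omega\subset\mathbb H^n$ with $0<|\Omega|<\infty$ satisfies
\begin{equation}\label{main}
\Lambda_P(\Omega)\geq\Lambda_P(\Omega^\star).
\end{equation}
If equality holds, then $\Omega$ is a geodesic ball with a relatively closed null set removed.
\end{theorem}

\begin{theorem}[\textbf{Lord Rayleigh's conjecture; spheres}]\label{thS}
Let $m\geq2$, and let $\Omega\subset\Sp^n$ be open with $0<|\Omega|<|\Sp^n|$. Inequality \eqref{main} and the statement on equality hold in each of the following cases:
\begin{itemize}
\item[(i)] $n\geq2m+1$, and either $P=\GP_m$ or $P$ is as in \eqref{P} with all $\mu_j\geq n(n-2)/4$;
\item[(ii)] $P=(-\Delta)^m$ and $n\geq10m^23^m$;
\item[(iii)] $P=(-\Delta)^m$, $n\geq4m+3$ and $|\Omega|\leq V_{n,m}$, where $V_{n,m}>0$ depends only on $n$ and $m$.
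\end{itemize}
\end{theorem}

Only part (iii) restricts the volume, and no regularity, connectedness or boundedness of $\Omega$ is assumed.

These theorems do not settle the whole problem. They say nothing about $n\leq2m$, which includes plates in $\mathbb H^2$ and $\mathbb H^3$. They concern constant curvature, not the curvature bounds of \cite{K1,K2}. Finally, the exponential bound in (ii) can be improved, but our method cannot make it subexponential, see Remark \ref{limit}.

The proof starts from a minimizer $u$ among all functions whose support has at most the given volume. We deform $u$ by the conformal gradient fields of the geodesic spheres around a point $o$, and sum the second variations. Summing over these fields is an idea of Lawson and Simons \cite{LS} and Xin \cite{Xin}, who used it for stable currents and harmonic maps. The point $o$ is chosen by a balancing condition, as in Weinberger \cite{We}, so that the volume is preserved to first order. The sum is negative unless $u$ is radial. To see this we expand $P$ in the operators $\GP_k$, each of which has an explicit symbol on a cylinder. Annuli are then excluded by moving the hole, in analogy with Hersch's result on eccentric membranes \cite{He}.

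\smallskip
\textit{Structure of the paper.} In \S\ref{s2} we fix the notation and collect facts on the operators $\GP_k$ and on spherical harmonics. In \S\ref{s3} we construct minimizers and derive their stability inequality. In \S\ref{s4} we prove that minimizers are radial. In \S\ref{s5} we exclude annuli. Theorems \ref{thH} and \ref{thS} are proved in \S\ref{s6}. Appendix \ref{app} contains the facts on ordinary differential operators used in \S\ref{s5}.

\section{Preliminaries}\label{s2}

From now on, $n$, $m$ and $P$ are as in one of the cases of Theorems \ref{thH} and \ref{thS}. In particular $n>2m\geq4$. Functions are real-valued, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the $L^2$ product and norm.

\subsection{The model spaces and the relaxed problem}

In polar coordinates $(r,\omega)\in(0,R_\kappa)\times\Sp^{n-1}$ around $o\in M$ the metric is ${\rm d}r^2+\sn^2r\,g_{\Sp^{n-1}}$. Here $\sn=\sin$ and $R_\kappa=\pi$ on the sphere, while $\sn=\sinh$ and $R_\kappa=\infty$ on the hyperbolic space. Let $M_o$ be $M$ with $o$ removed, and on the sphere also with $-o$ removed. Since $n>2m$, the space $C_c^\infty(M_o)$ is dense in $H^m(M)$.

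Covering $M$ by unit balls with bounded overlap and applying the H\"older and Sobolev inequalities in each of them, we get
\begin{equation}\label{sob}
\int_Tu^2\leq C\sup_{x\in M}|T\cap B_1(x)|^{2/n}\,\|u\|_{H^1}^2
\end{equation}
for all measurable $T\subset M$ and all $u\in H^1(M)$.

The spectrum of $A$ on $\mathbb H^n$ is $[(n-1)^2/4,\infty)$, and $c_j=\kappa\big((n-1)^2/4-(j-\frac12)^2\big)$. Hence all factors of $P$ and of $\GP_m$ are nonnegative operators, on both spaces. The quadratic form of $P$ is
\[
\cE(u)=\sum_{k=0}^mb_k\int_M|\mathcal D^ku|^2,\qquad b_m=1,
\]
where $\mathcal D^k=\Delta^{k/2}$ for even $k$ and $\mathcal D^k=\nabla\Delta^{(k-1)/2}$ for odd $k$. It is nonnegative, and $\cE(u)+\|u\|^2$ is comparable to $\|u\|^2_{H^m}$. The same holds for the form of $\GP_m$.

Fix $0<V<|M|$, with $V\leq V_{n,m}$ in the case of Theorem \ref{thS}(iii). Put
\[
\cA=\big\{u\in H^m(M):|\{u\neq0\}|\leq V\big\},\qquad
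\lambda=\inf_{0\neq u\in\cA}\frac{\cE(u)}{\|u\|^2},\qquad
\cQ(u)=\cE(u)-\lambda\|u\|^2 .
\]
Then $\cQ\geq0$ on $\cA$, and $\Lambda_P(\Omega)\geq\lambda$ whenever $|\Omega|\leq V$. A \emph{minimizer} is a nonzero $u\in\cA$ with $\cQ(u)=0$.

\subsection{Conformal powers of the Laplacian}\label{conf}

\begin{lemma}\label{newton}
In the cases of Theorem \ref{thH} and Theorem \ref{thS}{\rm(i)}, we have $P=\sum_{k=0}^ma_k\GP_k$ with $a_m=1$ and all $a_k\geq0$.
\end{lemma}

\begin{proof}
There is nothing to prove for $P=\GP_m$. In the other cases $\mu_j\geq c_k$ for all $j,k\leq m$, because $c_k<0$ on $\mathbb H^n$ and $c_k\leq n(n-2)/4$ on $\Sp^n$. Now apply $(A+\mu_j)\GP_k=\GP_{k+1}+(\mu_j-c_{k+1})\GP_k$ to one factor at a time.
\end{proof}

We use the following known fact \cite{GJMS,Br,Go}. If an open part of $M$ has the metric $e^{2\varphi}g_0$, with $g_0$ Euclidean, then there
\begin{equation}\label{cov}
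\GP_k=e^{-(n/2+k)\varphi}(-\Delta_0)^ke^{(n/2-k)\varphi}.
\end{equation}
Put $e^t=\tan(r/2)$ on the sphere and $e^t=\tanh(r/2)$ on the hyperbolic space. The metric of $M_o$ is then $\sn^2r\,({\rm d}t^2+g_{\Sp^{n-1}})$, and $e^{2t}({\rm d}t^2+g_{\Sp^{n-1}})$ is Euclidean.

Let $\mathcal H_\ell$ be the space of spherical harmonics of degree $\ell$ on $\Sp^{n-1}$. On it the Laplacian $\Delta_\omega$ of $\Sp^{n-1}$ equals $-\sigma_\ell$. We set
\[
\sigma_\ell=\ell(\ell+n-2),\qquad N_\ell=\ell+\frac n2-1,\qquad
p_k(N,\tau)=\prod_{j=0}^{k-1}\big((N+k-1-2j)^2+\tau^2\big),
\]
with $p_0=1$. For $Y\in\mathcal H_\ell$ we have $\Delta_0(e^{zt}Y)=(z-\ell)(z+\ell+n-2)e^{(z-2)t}Y$. Applying this $k$ times, starting from $z=k-n/2+{\rm i}\tau$, shows that $(-\Delta_0)^k(e^{zt}Y)=p_k(N_\ell,\tau)e^{(z-2k)t}Y$.

For $u\in C_c^\infty(M_o)$, regard $w_k=(\sn r)^{n/2-k}u$ as a compactly supported function on the cylinder $\mathcal C=\mathbb R\times\Sp^{n-1}$. By \eqref{cov},
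\begin{equation}\label{cyl}
\langle u,\GP_ku\rangle=\int_{\mathcal C}w_k\,C_kw_k
=\sum_{\ell\geq0}\int_{\mathbb R}p_k(N_\ell,\tau)\,\|\widehat w_{k,\ell}(\tau)\|^2\,{\rm d}\tau .
\end{equation}
Here $\widehat w_{k,\ell}$ is the Fourier transform in $t$ of the $\mathcal H_\ell$-component of $w_k$, and $C_k$ is the operator with symbol $p_k$. Since $p_k$ is even in $N$ and in $\tau$, the operator $C_k$ is a polynomial of degree $k$ in $\partial_t^2$ and $\Delta_\omega$.

For $k\leq m$ we have $N_\ell-k+1\geq n/2-k>0$. So \eqref{cyl} is comparable to $\|w_k\|^2_{H^k(\mathcal C)}$. Consequently $u\mapsto w_k$ extends to a bounded map $H^m(M)\to H^k(\mathcal C)$, and
\begin{equation}\label{equiv}
\|u\|_{H^m(M)}^2\asymp\|w_m\|_{H^m(\mathcal C)}^2+\|u\|^2 .
\end{equation}

\subsection{Conformal gradient fields}

Let $X_i$, $1\leq i\leq n$, be the gradient on $\Sp^{n-1}$ of the coordinate function $\omega_i$. Then
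\begin{equation}\label{X}
\dv X_i=-(n-1)\omega_i,\qquad \sum_i(X_if)^2=|\nabla f|^2,\qquad \sum_iX_i^2=\Delta_\omega .
\end{equation}

\begin{lemma}\label{split}
If $Y\in\mathcal H_\ell$ with $\ell\geq1$, then $X_iY=Y_i^-+Y_i^+$ with $Y_i^\pm\in\mathcal H_{\ell\pm1}$, and
\[
\sum_i\|Y_i^\pm\|^2=\sigma_\ell\,\theta_\ell^\pm\|Y\|^2,\qquad \theta_\ell^\pm=\frac12\mp\frac{n-2}{4N_\ell}.
\]
\end{lemma}

\begin{proof}
Extend $Y$ to a homogeneous harmonic polynomial. On the unit sphere $X_iY=\partial_iY-\ell\omega_iY$, and $\omega_iY-\partial_iY/(2N_\ell)\in\mathcal H_{\ell+1}$. Hence $Y_i^-=\frac{\ell+n-2}{2N_\ell}\partial_iY$. Moreover $\sum_i\|\partial_iY\|^2=(\ell^2+\sigma_\ell)\|Y\|^2=2\ell N_\ell\|Y\|^2$, which gives the formula for $Y_i^-$. The other one follows from $\sum_i\|X_iY\|^2=\sigma_\ell\|Y\|^2$.
\end{proof}

\section{Minimizers and their stability}\label{s3}

\subsection{Existence}

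\begin{proposition}\label{exist}
A minimizer exists.
\end{proposition}

\begin{proof}
Take $u_j\in\cA$ with $\|u_j\|=1$ and $\cQ(u_j)\to0$. This sequence is bounded in $H^m(M)$, so on the sphere compactness suffices. On $\mathbb H^n$ we use a translation argument in the manner of Lieb \cite{Li}.

Choose $\delta>0$ with $\delta^2V\leq1/2$. The integral of $u_j^2$ over $T_j=\{|u_j|>\delta\}$ is at least $1/2$. By \eqref{sob}, some unit ball meets $T_j$ in a set whose volume is bounded below independently of $j$. After applying isometries and passing to a subsequence, $u_j\to u\neq0$ weakly in $H^m$, strongly in $H^{m-1}_{\rm loc}$ and almost everywhere. By Fatou's lemma, $u\in\cA$.

Let $0\leq\eta\in C_c^\infty(M)$. Since $(1+s\eta)u_j\in\cA$ for all real $s$, the Cauchy--Schwarz inequality gives $\cQ(u_j,\eta u_j)\to0$ for the associated bilinear form. This expression is $\int\eta|\mathcal D^mu_j|^2$ plus compactly supported terms, each containing a factor of order less than $m$. Hence $\cQ(u,\eta u)\leq0$ by weak lower semicontinuity. Let $\eta$ increase to $1$ with uniformly bounded derivatives. Then $\cQ(u)\leq0$.
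\end{proof}

\subsection{The summed second variation}

We use the vector fields $Z_i=h(r)X_i$, where
\[
h=1\ \text{ for Theorems \ref{thH} and \ref{thS}(i)},\qquad h=\sin r\ \text{ for Theorem \ref{thS}(ii), (iii)}.
\]
In the second case write $x=(x_0,x_1,\dots,x_n)=(\cos r,\sin r\,\omega)$. Then
\begin{equation}\label{Zpoly}
Z_i=\sum_{j=1}^nx_jL_{ji},\qquad L_{ji}=x_j\partial_i-x_i\partial_j,
\end{equation}
so $Z_i$ is smooth on $\Sp^n$. In the first case $Z_i$ is smooth on $M_o$. Let $\Phi_{i,\varepsilon}$ be the flow of $Z_i$. It preserves $r$.

\begin{lemma}\label{smooth}
Let $u\in H^m(M)$. Then $\varepsilon\mapsto u\circ\Phi_{i,\varepsilon}$ is continuous into $H^m(M)$, and $\varepsilon\mapsto\cQ(u\circ\Phi_{i,\varepsilon})$ is smooth. The quadratic form
\[
\cS(u)=\frac12\sum_{i=1}^n\frac{{\rm d}^2}{{\rm d}\varepsilon^2}\Big|_{\varepsilon=0}\cQ(u\circ\Phi_{i,\varepsilon})
\]
is bounded on $H^m(M)$. For $u\in C_c^\infty(M_o)$, and for all smooth $u$ when $h=\sin r$,
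\begin{equation}\label{Sformula}
\cS(u)=\sum_i\langle Z_iu,PZ_iu\rangle+\langle h^2\Delta_\omega u,Pu\rangle .
\end{equation}
\end{lemma}

\begin{proof}
For a smooth flow on the sphere, a change of variables moves all dependence on $\varepsilon$ into the smooth coefficients of a quadratic form of order $m$. This gives the regularity claims for $h=\sin r$.

For $h=1$, use Lemma \ref{newton} and \eqref{cyl}. The function $w_k$ is replaced by its composition with the flow of $X_i$. After a change of variables, $C_k$ becomes an operator of order $2k$ whose coefficients are smooth in $(\varepsilon,\omega)$ and independent of $t$. This operator and its $\varepsilon$-derivatives define bounded forms on $H^k(\mathcal C)$. By \eqref{equiv}, the composition operators are uniformly bounded on $H^m(M)$ for bounded $\varepsilon$. Their strong continuity follows by density.

Let $J_{i,\varepsilon}$ be the Jacobian of $\Phi_{i,-\varepsilon}$. By \eqref{X}, every $f\in C_c^\infty(M_o)$ satisfies
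\[
\sum_i\partial_\varepsilon^2\big|_{0}\int_M f\circ\Phi_{i,\varepsilon}=\int_M h^2\Delta_\omega f=0 .
\]
Therefore
\begin{equation}\label{jac}
\partial_\varepsilon\big|_0J_{i,\varepsilon}=(n-1)h\omega_i,\qquad \sum_i\partial_\varepsilon^2\big|_0J_{i,\varepsilon}=0 .
\end{equation}
So the term $\lambda\|u\|^2$ contributes nothing to $\cS$. Differentiating $\cE$ twice and using $\sum_iZ_i^2=h^2\Delta_\omega$ gives \eqref{Sformula}.
\end{proof}

We say that $o$ \emph{balances} a set $S$ of finite volume if $\int_Sh(r)\,\omega=0$ in polar coordinates around $o$. Such a point exists whenever $|S|>0$.

If $h=\sin r$, take $o$ in the direction of $\int_Sx\in\mathbb R^{n+1}$, or any $o$ if this vector is zero. If $h=1$, fix $o_0\in M$ and minimize
\[
F(o)=\int_S\big(d(o,x)-d(o_0,x)\big)\,{\rm d}x .
\]
By dominated convergence, $F$ is differentiable with gradient $-\int_S\omega$. On $\mathbb H^n$ it tends to $+\infty$ as $o\to\infty$, since some fixed ball contains more than half of $S$. So $F$ has a minimum point, and that point balances $S$.

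\begin{proposition}\label{stable}
If $u$ is a minimizer and $o$ balances $S=\{u\neq0\}$, then $\cS(u)\geq0$.
\end{proposition}

\begin{proof}
Put $u_{i,\varepsilon}=u\circ\Phi_{i,\varepsilon}$ and $S_{i,\varepsilon}=\{u_{i,\varepsilon}\neq0\}$. Then $|S_{i,\varepsilon}|=\int_SJ_{i,\varepsilon}$. By \eqref{jac} and the balancing condition,
\begin{equation}\label{vol}
|S_{i,\varepsilon}|-|S|=O(\varepsilon^2),\qquad
\sum_i\big(|S_{i,\varepsilon}|+|S_{i,-\varepsilon}|-2|S|\big)=o(\varepsilon^2).
\end{equation}

Since $0<|S|<|M|$, there is a smooth compactly supported vector field $W$ with $v=\int_S\dv W\neq0$. Let $\Psi_s$ be its flow. Uniformly for small $\varepsilon$,
\[
|\{u_{i,\varepsilon}\circ\Psi_s\neq0\}|=|S_{i,\varepsilon}|-s\int_{S_{i,\varepsilon}}\dv W+O(s^2),\qquad
\cQ(u_{i,\varepsilon}\circ\Psi_s)=\cQ(u_{i,\varepsilon})+s\,\cQ_W(u_{i,\varepsilon})+O(s^2),
\]
where $\cQ_W$ is a bounded quadratic form on $H^m(M)$. The integral in the first formula tends to $v$ as $\varepsilon\to0$. Hence there is $s=(|S_{i,\varepsilon}|-|S|)/v+o(\varepsilon^2)$ for which the volume on the left equals $|S|$. The corresponding function belongs to $\cA$, so
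\[
0\leq\cQ(u_{i,\varepsilon})+\frac{\cQ_W(u)}v\big(|S_{i,\varepsilon}|-|S|\big)+o(\varepsilon^2).
\]
Add these inequalities for $\pm\varepsilon$ and for all $i$. By \eqref{vol} and $\cQ(u)=0$, we obtain $0\leq2\varepsilon^2\cS(u)+o(\varepsilon^2)$.
\end{proof}

\section{Radial symmetry of minimizers}\label{s4}

The aim of this section is the following result.

\begin{theorem}\label{radial}
A minimizer $u$ is radial around every point that balances $\{u\neq0\}$.
\end{theorem}

By Proposition \ref{stable}, it suffices to show that $\cS(u)<0$ for every non-radial $u\in\cA$.

The form \eqref{Sformula} is invariant under the orthogonal group acting on $\omega$. Expand $u=\sum_Yv_Y(r)Y(\omega)$ in an orthonormal basis of spherical harmonics. By Schur's lemma, $\cS(u)=\sum_Y\cS(v_YY)$. The radial term contributes zero.

\subsection{Nonnegative combinations of conformal powers}

Here $h=1$. The factor $(\sn r)^{n/2-k}$ commutes with $X_i$. So \eqref{cyl}, \eqref{Sformula} and Lemmas \ref{newton} and \ref{split} give, for $u\in C_c^\infty(M_o)$,
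\begin{equation}\label{Sdiag}
-\cS(u)=\sum_{k=1}^ma_k\sum_{\ell\geq1}\sigma_\ell\int_{\mathbb R}d_{k,\ell}(\tau)\,\|\widehat w_{k,\ell}(\tau)\|^2\,{\rm d}\tau,
\end{equation}
where
\[
d_{k,\ell}(\tau)=p_k(N_\ell,\tau)-\theta_\ell^-p_k(N_\ell-1,\tau)-\theta_\ell^+p_k(N_\ell+1,\tau).
\]

\begin{lemma}\label{key}
Let $\ell\geq1$ and $\tau\in\mathbb R$. Then $d_{1,\ell}=n-3$, and
\[
d_{k,\ell}(\tau)>k(n-2k-1)\,p_{k-1}(N_\ell,\tau)\qquad\text{for }2\leq k<n/2 .
\]
\end{lemma}

\begin{proof}
Put $N=N_\ell$, so that $N\geq n/2>k$. Put $f(x)=x^2+\tau^2$, and omit $\tau$ from the notation. By definition, $p_k(N\pm1)=p_{k-1}(N)f(N\pm k)$. Since $\theta_\ell^-+\theta_\ell^+=1$ and $\theta_\ell^--\theta_\ell^+=(n-2)/(2N)$,
\begin{equation}\label{d}
d_{k,\ell}=p_k(N)-p_{k-1}(N)\big(f(N)+k^2-k(n-2)\big).
\end{equation}
This gives the claim for $k=1$. For $k\geq2$ it remains to prove that
\begin{equation}\label{ratio}
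p_k(N)>p_{k-1}(N)\big(f(N)-k(k-1)\big).
\end{equation}

Let $I=\{-(k-2),-(k-4),\dots,k-2\}$, a set with $k-1$ elements. Then $p_{k-1}(N)=\prod_{i\in I}f(N+i)$, and
\[
p_k(N)^2=f(N-k+1)f(N+k-1)\prod_{i\in I}f(N+i-1)f(N+i+1).
\]
We have $f(x-c)f(x+c)=(f(x)-c^2)^2+4c^2\tau^2$. Put $G=f(N)-(k-1)^2$. Since $G>0$ and $f(N+i)>1$ for $i\in I$, it follows that
\begin{equation}\label{prod}
\frac{p_k(N)}{p_{k-1}(N)}\geq G\prod_{i\in I}\Big(1-\frac1{f(N+i)}\Big)\geq G\Big(1-\sum_{i\in I}\frac1{f(N+i)}\Big).
\end{equation}
By telescoping,
\[
\sum_{i\in I}\frac1{(N+i)^2}<\frac12\sum_{i\in I}\Big(\frac1{N+i-1}-\frac1{N+i+1}\Big)=\frac{k-1}{N^2-(k-1)^2}.
\]
So the harmonic mean of the numbers $(N+i)^2$ exceeds $N^2-(k-1)^2$. The harmonic mean is superadditive, hence that of the numbers $f(N+i)$ exceeds $G$. The right side of \eqref{prod} is therefore larger than $G-(k-1)$, which is \eqref{ratio}.
\end{proof}

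Since $n\geq2m+1$, all $d_{k,\ell}$ in \eqref{Sdiag} are positive. Also $a_k\geq0$ and $a_m=1$. By density and Fatou's lemma, every $u\in H^m(M)$ satisfies
\[
-\cS(u)\geq\sum_{\ell\geq1}\sigma_\ell\int_{\mathbb R}d_{m,\ell}(\tau)\,\|\widehat w_{m,\ell}(\tau)\|^2\,{\rm d}\tau .
\]
The right side is positive unless $u$ is radial. This proves Theorem \ref{radial} in the cases of Theorem \ref{thH} and Theorem \ref{thS}(i).

\subsection{Powers of the Laplacian on the sphere}\label{pure}

Now $P=A^m$ and $h=\sin r$. Lemma \ref{newton} is not available, so we compute in the eigenfunctions of $A$.

Fix a normalized $Y\in\mathcal H_\ell$ with $\ell\geq1$. The functions $v(r)Y$ have an orthonormal basis $(e_k)_{k\geq\ell}$, where $e_k$ is a spherical harmonic of degree $k$ on $\Sp^n$. Put
\[
\lambda_k=k(k+n-1),\qquad g_k=\lambda_k-\lambda_{k-1}=2k+n-2,\qquad q(x)=\big(x(x+n-1)\big)^m,\qquad q_k=q(k).
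\]
Then $Ae_k=\lambda_ke_k$ and $Pe_k=q_ke_k$.

Multiplication by a coordinate function changes the degree by $\pm1$. So $x_0e_k=\gamma_{k+1}e_{k+1}+\gamma_ke_{k-1}$, with $\gamma_\ell=0$. By \eqref{Zpoly}, $Z_ie_k$ also has components only in the degrees $k\pm1$. Let $\sigma_\ell U_k$ and $\sigma_\ell D_k$ be the sums over $i$ of the squared norms of its components in degrees $k+1$ and $k-1$, respectively. By \eqref{X},
\begin{equation}\label{gram}
\sum_i\langle Z_ie_k,Z_ie_j\rangle=\sigma_\ell\langle(1-x_0^2)e_k,e_j\rangle .
\end{equation}

We need three bounds on these coefficients. Put $\xi_k=\|x_0e_k\|^2\in[0,1]$. For an eigenfunction $e_k$ and a smooth function $f$ we have $\langle fe_k,(A-\lambda_k)fe_k\rangle=\int|\nabla f|^2e_k^2$. With $f=x_0$ this reads
\[
g_{k+1}\gamma_{k+1}^2-g_k\gamma_k^2=1-\xi_k\leq1 .
\]
Summing from $\ell$ to $k$ gives $g_{k+1}\gamma_{k+1}^2\leq k$.

Next apply the same identity with $f=\sin r$, and use Lemma \ref{split} together with $\theta_\ell^-\sigma_{\ell-1}+\theta_\ell^+\sigma_{\ell+1}-\sigma_\ell=3-n$. This gives
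\[
\sum_i\langle Z_ie_k,(A-\lambda_k)Z_ie_k\rangle=\sigma_\ell(\xi_k+3-n).
\]
Together with \eqref{gram}, we obtain
\begin{equation}\label{sumrule}
g_kD_k-g_{k+1}U_k=n-3-\xi_k,\qquad U_k+D_k=1-\xi_k .
\end{equation}
In particular $(g_k+g_{k+1})U_k\leq g_k-(n-4)=2k+2$. Consequently
\begin{equation}\label{coef}
g_k(D_k-U_k)\geq n-4,\qquad g_kU_k\leq k+1,\qquad g_k\max\{\gamma_k^2,\gamma_{k+1}^2\}\leq k .
\end{equation}

Let $u=\sum_kv_ke_k$ be a finite sum, and put $\delta_k=q_{k+1}-2q_k+q_{k-1}$. The polynomial $q$ has nonnegative coefficients, so $\delta_k$ is nonnegative and nondecreasing for $k\geq1$. The only degree shared by $Z_ie_k$ and $Z_ie_{k+2}$ is $k+1$, and $\langle(1-x_0^2)e_k,e_{k+2}\rangle=-\gamma_{k+1}\gamma_{k+2}$. Hence \eqref{Sformula} and \eqref{gram} give
\begin{equation}\label{tri}
-\frac{\cS(u)}{\sigma_\ell}=\sum_k\big[(D_k-U_k)(q_k-q_{k-1})-U_k\delta_k\big]v_k^2-\sum_k\gamma_{k+1}\gamma_{k+2}\,\delta_{k+1}v_kv_{k+2}.
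\end{equation}
Use $2|\gamma_{k+1}\gamma_{k+2}v_kv_{k+2}|\leq\gamma_{k+1}^2v_k^2+\gamma_{k+2}^2v_{k+2}^2$ and \eqref{coef}. We arrive at
\begin{equation}\label{beta}
-\cS(u)\geq\sigma_\ell\sum_k\beta_kv_k^2,\qquad
\beta_k=\frac{(n-4)(q_k-q_{k-1})-(2k+1)\delta_{k+1}}{g_k}.
\end{equation}

\smallskip
\textit{The case $n\geq10m^23^m$.} Since $q$ is convex and $q(0)=0$, we have $q_k-q_{k-1}\geq q_k/k$. Since $q$ has degree $2m$ and nonnegative coefficients,
\[
\delta_{k+1}\leq q''(k+2)\leq\frac{4m^2q_{k+2}}{(k+2)^2},\qquad q_{k+2}\leq3^m\Big(1+\frac2n\Big)^mq_k\leq1.02\cdot3^mq_k .
\]
Also $k(2k+1)\leq2(k+2)^2$. Therefore $g_k\beta_k\geq(n-4-8.2\,m^23^m)\,q_k/k>0$ for all $k\geq1$. Sum \eqref{beta} over $Y$, and extend it to $H^m(M)$ by density and Fatou's lemma. It follows that $\cS(u)<0$ for every non-radial $u$.

\smallskip
\textit{The case $n\geq4m+3$.} As $k\to\infty$, we have $\beta_k\sim m(n-4m-2)k^{2m-2}$. Since $m\geq2$, there are $c,C>0$, depending only on $n$ and $m$, such that $\beta_k\geq c(1+\lambda_k)-C$ for all $k\geq1$. The fields $L_{ij}$, $1\leq i<j\leq n$, commute with $A$, and $\sum_{i<j}L_{ij}^2=\Delta_\omega$. So \eqref{beta}, summed over $Y$ and extended by density, gives
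\[
-\cS(u)\geq\sum_{i<j}\big(c\|L_{ij}u\|_{H^1}^2-C\|L_{ij}u\|^2\big),\qquad u\in H^m(M).
\]
If $u\in\cA$, then $L_{ij}u$ vanishes almost everywhere outside a set of volume $V$. Choose $V_{n,m}$ so small that \eqref{sob} gives $C\|L_{ij}u\|^2\leq\frac c2\|L_{ij}u\|_{H^1}^2$ whenever $V\leq V_{n,m}$. Then $\cS(u)<0$ unless all $L_{ij}u$ vanish, that is, unless $u$ is radial.

This completes the proof of Theorem \ref{radial}. \hfill$\square$

\begin{remark}\label{limit}
For $k=\ell=1$ we have $\xi_1=1/(n+3)$, and \eqref{sumrule} gives $U_1=\frac{n+5}{(n+1)(n+3)}>\frac1{n+1}$. By \eqref{tri}, $-\cS(e_1)/\sigma_1=D_1q_1-U_1(q_2-q_1)$. Since $q_2\geq2^mq_1$, this is negative for $n\leq2^m-2$. So the form $\cS$ of $A^m$ on the sphere is not negative on all non-radial functions unless $n$ is exponentially large in $m$. This is a limitation of the proof, and it does not show that \eqref{main} fails.
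\end{remark}

\section{Clamped annuli are not optimal}\label{s5}

\begin{proposition}\label{annulus}
Let $\Omega=\{a<r<b\}$, where $0<a<b<R_\kappa$ and $|\Omega|\leq V$. Then $H_0^m(\Omega)$ contains no radial minimizer.
\end{proposition}

\begin{proof}
Suppose that $u=f(r)\in H^m_0(\Omega)$ is a minimizer. Then $\lambda=\Lambda_P(\Omega)$, and $u$ is a first eigenfunction of $\Omega$. Let $\mathsf L_\ell$ be the ordinary differential operator by which $P$ acts on functions $g(r)Y$ with $Y\in\mathcal H_\ell$. Let $\mathsf G_\ell$ be its inverse under clamped conditions at $a$ and $b$. Products of functions of $r$ are taken in $L^2((a,b),\varrho\,{\rm d}r)$, where $\varrho=\sn^{n-1}$. The function $f$ is analytic on $[a,b]$, since it solves $\mathsf L_0f=\lambda f$.

\smallskip
\textit{Step 1: two spectral facts.} By Lemma \ref{ode}(iii), $\mathsf G_0$ is positive definite and preserves nonnegativity. So $\lambda>0$, and $|f|$ maximizes the Rayleigh quotient of $\mathsf G_0$, as $f$ does. Hence $|f|$ is an analytic eigenfunction too, and we may assume that $f\geq0$. By Lemma \ref{ode}(ii), $f>0$ on $(a,b)$, and its zeros at $a$ and $b$ have order exactly $m$. Thus $\zeta=f'$ has zeros of order exactly $m-1$ at both ends, and
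\begin{equation}\label{zeta}
\zeta^{(m-1)}(a)>0,\qquad \zeta<0\ \text{ near }b .
\end{equation}

Next we claim that
\begin{equation}\label{gap}
\lambda\|\mathsf G_1\|<1 .
\end{equation}
The non-strict inequality follows from the definition of $\lambda$. Equality would give a minimizer $g(r)\omega_1\in H_0^m(\Omega)$ with $g$ analytic. It would be nonzero almost everywhere in $\Omega$, and the centre $o$ balances $\Omega$. This contradicts Theorem \ref{radial}.

\smallskip
\textit{Step 2: moving the hole.} Let $X$ be the Killing field with $Xr=\omega_1$, and let $\tau_\varepsilon$ be its flow. Then $Xu=\zeta(r)\omega_1$ in $\Omega$. Since $X$ commutes with $P$, we have $(\mathsf L_1-\lambda)\zeta=0$. Take a smooth function $\chi=\chi(r)$ equal to $1$ near $[0,a]$ and to $0$ near $[b,R_\kappa)$. For $z\in C_c^\infty(\Omega)$ put
\[
u_\varepsilon=\chi\cdot(u\circ\tau_\varepsilon)+(1-\chi)u+\varepsilon z .
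\]
For small $\varepsilon$, this function is smooth and clamped on the domain $\Omega_\varepsilon$ obtained from $\Omega$ by moving the hole isometrically. Since $|\Omega_\varepsilon|=|\Omega|$, we have $u_\varepsilon\in\cA$.

Inside $\Omega_\varepsilon$, the function $(P-\lambda)u_\varepsilon$ vanishes outside a fixed compact subset of $\Omega$. Put $\phi=\chi Xu+z$ and expand in $\varepsilon$ on that compact set:
\[
0\leq\cQ(u_\varepsilon)=\varepsilon\int_\Omega u(P-\lambda)\phi+\varepsilon^2\int_\Omega\phi(P-\lambda)\phi+\frac{\varepsilon^2}2\int_\Omega u[P,\chi]X^2u+O(\varepsilon^3).
\]
The coefficient of $\varepsilon$ must vanish.

The last integral vanishes as well. The operator $[P,\chi]$ is skew-symmetric, with coefficients compactly supported in $\Omega$, and $[X,[P,\chi]]=[P,X\chi]$. Hence
\[
\int_\Omega u[P,\chi]X^2u=-\int_\Omega Xu\,[P,\chi]Xu-\int_\Omega u\,[P,X\chi]Xu=0 .
\]
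The first term on the right is zero by skew-symmetry. The second is zero because $X\chi\in C_c^\infty(\Omega)$, while $u$ and $Xu$ are annihilated by $P-\lambda$ in $\Omega$.

We conclude that $\int_\Omega\phi(P-\lambda)\phi\geq0$. Take $z=g(r)\omega_1$, and put
\[
T=(\mathsf L_1-\lambda)(\chi\zeta)=[\mathsf L_1,\chi]\zeta\in C_c^\infty(a,b).
\]
The inequality becomes
\begin{equation}\label{second}
\langle\chi\zeta,T\rangle+2\langle g,T\rangle+\langle g,(\mathsf L_1-\lambda)g\rangle\geq0 .
\end{equation}
By density it holds for all smooth $g$ that are clamped at $a$ and $b$.

\smallskip
\textit{Step 3: the contradiction.} By \eqref{gap}, there is a clamped solution $g$ of $(\mathsf L_1-\lambda)g=-T$. Put $\psi=(1-\chi)\zeta-g$. Then $(\mathsf L_1-\lambda)\psi=0$. Moreover $\psi$ has a zero of order at least $m$ at $a$, and $\psi-\zeta$ has one at $b$.

Since $\langle\zeta,T\rangle=0$ by skew-symmetry, the left side of \eqref{second} equals $\langle\chi\zeta+g,T\rangle=-\langle\psi,T\rangle$. We evaluate this by Green's formula. The boundary terms at $b$ vanish because of $\chi$. Those at $a$ are multiples of $\psi^{(i)}(a)\zeta^{(j)}(a)$ with $i+j\leq2m-1$, so only $(i,j)=(m,m-1)$ remains. The leading coefficient of $\mathsf L_1$ is $(-1)^m$, and we obtain
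\begin{equation}\label{sign}
0\leq-\langle\psi,T\rangle=\varrho(a)\,\psi^{(m)}(a)\,\zeta^{(m-1)}(a).
\end{equation}

Let $\psi_0$ solve $\mathsf L_1\psi_0=0$, with the same derivatives of orders $0,\dots,m-1$ as $\psi$ at both ends. It has $m$ zeros at $a$ and $m-1$ zeros at $b$, and it is negative near $b$ by \eqref{zeta}. By Lemma \ref{ode}(i) it has no further zeros. Hence $\psi_0<0$ on $(a,b)$ and $\psi_0^{(m)}(a)<0$.

Finally, $\psi=\psi_0+\lambda\mathsf G_1\psi$. By \eqref{gap} and Lemma \ref{ode}(iii),
\[
\psi=\sum_{j\geq0}(\lambda\mathsf G_1)^j\psi_0\leq\psi_0 .
\]
Thus $\psi^{(m)}(a)\leq\psi_0^{(m)}(a)<0$. This contradicts \eqref{zeta} and \eqref{sign}.
\end{proof}

\section{Lord Rayleigh's conjecture: proof of Theorems \ref{thH} and \ref{thS}}\label{s6}

Let $V=|\Omega|$. A minimizer exists by Proposition \ref{exist}. Let $u$ be any minimizer. By Theorem \ref{radial}, $u=f(r)$ around some point $o$. Here $f\in H^m_{\rm loc}(0,R_\kappa)\subset C^{m-1}(0,R_\kappa)$.

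Let $O$ be the open set where $(f,f',\dots,f^{(m-1)})\neq0$. Almost everywhere on $\{f=0\}$, all derivatives of $f$ up to order $m$ vanish. So $O$ agrees with $\{f\neq0\}$ up to a null set.

For a component $I$ of $O$, let $u_I$ be equal to $u$ where $r\in I$, and to zero elsewhere. The derivatives of $f$ up to order $m-1$ vanish at those endpoints of $I$ that lie in $(0,R_\kappa)$. Hence $u_I\in\cA$. The form $\cQ$ is local, so $0=\cQ(u)=\sum_I\cQ(u_I)$. All terms are nonnegative, so every $u_I$ is a minimizer.

By Proposition \ref{annulus}, the set $\{r\in I\}$ is not an annulus. Its volume is at most $V<|M|$. It is therefore a geodesic ball $B$ with its centre removed, where the centre is $o$ or, on the sphere, possibly $-o$. Since $u_I\in H^m(M)$ vanishes outside $B$, we have $u_I\in H_0^m(B)$. Let $B^\star\supset B$ be the concentric ball of volume $V$. Then
\[
\lambda\leq\Lambda_P(B^\star)\leq\frac{\cE(u_I)}{\|u_I\|^2}=\lambda .
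\]
Thus $\Lambda_P(\Omega)\geq\lambda=\Lambda_P(B^\star)$, which is \eqref{main}.

The same inequalities show that $u_I$ is an eigenfunction of $B^\star$. It is therefore analytic in $B^\star$, which forces $B=B^\star$. So for every minimizer $u$, the set $\{u\neq0\}$ is a geodesic ball of volume $V$, up to a null set.

Suppose now that $\Lambda_P(\Omega)=\lambda$. The embedding $H_0^m(\Omega)\subset L^2$ is compact. On $\mathbb H^n$ this follows from Rellich's theorem and from \eqref{sob}, applied to the part of $\Omega$ outside a large ball. So $H_0^m(\Omega)$ contains a minimizer. Hence $\Omega$ contains a geodesic ball $B^\star$ of volume $|\Omega|$, up to a null set. Since $\Omega$ is open, it follows that $\Omega\subset B^\star$ and $|B^\star\setminus\Omega|=0$. \hfill$\square$

\appendix

\section{Disconjugate operators}\label{app}

The following facts are classical, see P\'olya \cite{Po} and Coppel \cite{Co}. We include the short proofs. The notation is that of \S\ref{s5}, and zeros are counted with multiplicity.

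\begin{lemma}\label{ode}
Let $0<a<b<R_\kappa$, let $\ell\geq0$, and let $g$ be smooth on $[a,b]$.
\begin{itemize}
\item[(i)] If $\mathsf L_\ell g=0$ and $g$ has $2m$ zeros in $[a,b]$, then $g=0$.
\item[(ii)] Suppose that $\mathsf L_\ell g\geq0$ and that $\mathsf L_\ell g$ vanishes on no interval. If $g$ has zeros of order at least $m$ at $a$ and $b$, then these orders are exactly $m$, and $g$ has no zero in $(a,b)$.
\item[(iii)] The operator $\mathsf G_\ell$ exists. It is compact, self-adjoint and positive definite, and it maps nonnegative functions to nonnegative functions.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $\mathsf L_\ell$ is the product of the $m$ operators
\[
-\varrho^{-1}\partial_r\,\varrho\,\partial_r+\sigma_\ell\sn^{-2}+\mu_j .
\]
Since $A+\mu_j\geq0$ on $M$, each of them is nonnegative on all compact subintervals of $(0,R_\kappa)$ with Dirichlet conditions. It is positive definite there, by strict monotonicity of the first eigenvalue with respect to the interval. So it annihilates a function $y_j$ that is positive on $[a,b]$, and it equals $-(\varrho y_j)^{-1}\partial_r\,\varrho y_j^2\,\partial_r\,y_j^{-1}$. Therefore
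\[
\mathsf L_\ell=(-1)^m\rho_{2m}\,\partial_r\,\rho_{2m-1}\cdots\partial_r\,\rho_0
\]
with smooth positive functions $\rho_i$. Put $g_0=\rho_0g$ and $g_i=\rho_ig_{i-1}'$. By Rolle's theorem, each step loses at most one zero.

In (i), each of $g_0,\dots,g_{2m-1}$ has a zero, and $g_{2m}=0$. Hence $g_{2m-1},\dots,g_0$ vanish in turn.

In (ii), suppose that there is a further zero. Then we can select $2m+1$ zeros of $g$, with multiplicities at most $m+1\leq2m-1$. So $g_{2m-1}$ has two distinct zeros. This is impossible, because $g_{2m-1}$ is strictly monotone.

For (iii), the clamped realization of $\mathsf L_\ell$ is self-adjoint and nonnegative, and it has compact resolvent. By (i) it is injective. If $k>0$ is smooth on $[a,b]$, then $\mathsf G_\ell k$ has no interior zero by (ii). It is positive because $\langle k,\mathsf G_\ell k\rangle>0$. Approximation gives the claim for all $k\geq0$.
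\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. S. Ashbaugh, R. D. Benguria, \emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions}, Duke Math. J. 78 (1995), 1--17.

\bibitem{AL} M. S. Ashbaugh, R. S. Laugesen, \emph{Fundamental tones and buckling loads of clamped plates}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 23 (1996), 383--402.

\bibitem{BM} P. B\'erard, D. Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 513--541.

\bibitem{Br} T. P. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995), 3671--3742.

\bibitem{Co} W. A. Coppel, \emph{Disconjugacy}, Lecture Notes in Math. 220, Springer, 1971.

\bibitem{DSZ1} G. Dai, Y. Sun, Y. Zhang, \emph{Rayleigh's conjecture for clamped plates in dimensions four and five}, arXiv:2611.29957.

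\bibitem{DSZ2} G. Dai, Y. Sun, Y. Zhang, \emph{Rayleigh's conjecture for clamped plates in dimensions six and higher}, arXiv:2612.19965.

\bibitem{DHN} G. De Philippis, J. Hirsch, M. Nahon, \emph{Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}, arXiv:2609.12180.

\bibitem{Go} A. R. Gover, \emph{Laplacian operators and $Q$-curvature on conformally Einstein manifolds}, Math. Ann. 336 (2006), 311--334.

\bibitem{GJMS} C. R. Graham, R. Jenne, L. J. Mason, G. A. J. Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. 46 (1992), 557--565.

\bibitem{He} J. Hersch, \emph{The method of interior parallels applied to polygonal or multiply connected membranes}, Pacific J. Math. 13 (1963), 1229--1238.

\bibitem{K1} A. Krist\'aly, \emph{Fundamental tones of clamped plates in nonpositively curved spaces}, Adv. Math. 367 (2020), 107113.

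\bibitem{K2} A. Krist\'aly, \emph{Lord Rayleigh's conjecture for vibrating clamped plates in positively curved spaces}, arXiv:2204.11455.

\bibitem{KM} A. Krist\'aly, A. Mondino, \emph{Principal frequency of clamped plates on ${\sf RCD}(0,N)$ spaces: sharpness, rigidity and stability}, arXiv:2409.04337.

\bibitem{LS} H. B. Lawson, J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973), 427--450.

\bibitem{Le} R. Leylekian, \emph{Existence of an optimal shape for the first eigenvalue of polyharmonic operators}, 2025.

\bibitem{Li} E. H. Lieb, \emph{On the lowest eigenvalue of the Laplacian for the intersection of two domains}, Invent. Math. 74 (1983), 441--448.

\bibitem{Na} N. S. Nadirashvili, \emph{Rayleigh's conjecture on the principal frequency of the clamped plate}, Arch. Rational Mech. Anal. 129 (1995), 1--10.

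\bibitem{Po} G. P\'olya, \emph{On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. 24 (1922), 312--324.

\bibitem{Ray} J. W. S. Rayleigh, \emph{The Theory of Sound}, Macmillan, London, 1877.

\bibitem{Su} D. Suragan, \emph{Rayleigh's conjecture in dimensions four and five}, arXiv:2611.11250.

\bibitem{Sz} G. Szeg\H o, \emph{On membranes and plates}, Proc. Nat. Acad. Sci. U.S.A. 36 (1950), 210--216.

\bibitem{Ta} G. Talenti, \emph{On the first eigenvalue of the clamped plate}, Ann. Mat. Pura Appl. 129 (1981), 265--280.

\bibitem{We} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. 5 (1956), 633--636.

\bibitem{Xin} Y. L. Xin, \emph{Some results on stable harmonic maps}, Duke Math. J. 47 (1980), 609--613.

\end{thebibliography}

\end{document}
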